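# Modular symbols and continued fractions with a fixed denominator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Mazur and Rubin that modular symbols with denominator $q$ become normally distributed as $q\to\infty$, with variance $C\log q+D_{\gcd(q,N)}+o(1)$. There is no average over $q$ and no condition on its factorization. The result holds for central values of additive twists of holomorphic and Maass cusp forms of any level. We also prove that the number of steps in the Euclidean algorithm is asymptotically Gaussian for a fixed denominator. The same method gives the fixed-denominator limit laws for Dedekind sums and for the sum and the maximum of the partial quotients.

## 1. Introduction

We write $\mathbb E_q$ and $\mathbb P_q$ for expectation and probability when $a$ is uniform in $(\mathbb Z/q)^\times$, and $\bar a$ for the inverse of $a$. As usual, $\varphi$ is Euler's function, $\tau$ is the divisor function, and $e(x)=e^{2\pi ix}$.

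### 1.1. Modular symbols

Let $f\ne0$ be a cusp form for $\Gamma_0(N)$, either holomorphic of even weight $k$ or an even or odd Maass form:
$$f(z)=\sum_{n\ge1}\lambda(n)n^{\frac{k-1}2}e(nz)\qquad\text{or}\qquad f(z)=\sum_{n\ne0}\lambda(n)\sqrt y\,K_{i\nu}(2\pi|n|y)e(nx).$$
For rational $x$, the additive twist $L(s,f,x)=\sum_{n\ge1}\lambda(n)e(nx)n^{-s}$ is entire. By Rankin–Selberg theory, $\sum_{1\le n\le X}|\lambda(n)|^2\sim R_fX$ with $R_f>0$.

If $f$ is attached to an elliptic curve, the real and imaginary parts of $L(\frac12,f,x)$ are the modular symbols $[x]^\pm$, up to periods. For Hecke forms of level one and prime $q$, the values $L(\frac12,f,a/q)$ are the twisted first moments whose reciprocity law is studied by Dasgupta, Khan and Tang [DKT]. A principal use of such laws has been to find the distribution of these values on average over $q$. We find it for each large $q$.

**Theorem 1.** *Let $q\to\infty$ through all positive integers, and let $a$ be uniform in $(\mathbb Z/q)^\times$.*

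*(a) The variable $L(\frac12,f,a/q)/\sqrt{R_f\log q}$ converges in distribution, and in all moments, to $G_1+iG_2$, where $G_1,G_2$ are independent standard normal variables.*

*(b) There is $\delta>0$ such that, for real $\theta$, the variable $\mathcal L=\operatorname{Re}\big(e^{-i\theta}L(\frac12,f,a/q)\big)$ satisfies*
$$\mathbb E_q\mathcal L\ll q^{-\delta},\qquad \mathbb E_q\mathcal L^2=R_f\log q+D+O(q^{-\delta}),$$
*where $D$ depends only on $f$, $\theta$ and $\gcd(q,N)$.*

For elliptic curves this proves both parts of the conjecture of Mazur and Rubin [MR, Conjecture 4.3]; see also [LS, §1].

Petridis and Risager [PR] proved the conjecture on average over $q\le Q$, with $N$ squarefree for the variance. Other proofs and extensions, all on average, are in [LS, No, BD, DN]. The recent paper [A1] treats general automorphic forms. It notes that its method could reach averages over $[Q,Q+Q^{1-\delta}]$, and it poses the fixed-denominator problem. The paper [A2] averages over squarefree $q$.

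For individual prime $q$, the variance was computed by Blomer, Fouvry, Kowalski, Michel, Milićević and Sawin [B+]. Closely related second moments are now known for general moduli [MQW]. To our knowledge, the normal law for individual denominators was open even for primes.

### 1.2. Continued fractions

Write $a/q=[0;a_1,\dots,a_n]$ with $a_n\ge2$, and let $s(a,q)$ be the Dedekind sum.

**Theorem 2.** *Let $q\to\infty$ through all positive integers, and let $a$ be uniform in $(\mathbb Z/q)^\times$.*

*(a) Let $c:\mathbb N\to[0,\infty)$ be nonzero, with $c(m)\ll\log 2m$. Let $\mu_c,\sigma_c>0$ be the constants of Baladi and Vallée. Then*
$$\frac{\sum_jc(a_j)-\mu_c\log q}{\sigma_c\sqrt{\log q}}$$
*converges to the standard normal law. In particular, the length $n$ is asymptotically Gaussian.*

*(b) $2\pi s(a,q)/\log q$ converges to the standard Cauchy law.*

*(c) $\big(\sum_ja_j-\frac{12}{\pi^2}\log q\log\log q\big)/\log q$ converges to the stable law of index one found in [BD].*

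*(d) For each $t>0$, $\mathbb P_q(\max_ja_j\le t\log q)\to\exp(-12/(\pi^2t))$.*

Each statement is known when $a/q$ is replaced by a uniformly random reduced fraction in $(0,1)$ of denominator *at most* $q$. This is due to Hensley [H2] and Baladi–Vallée [BV] for (a), Vardi [Va] for (b), Bettin–Drappeau [BD] for (c), and Hensley [H1] for (d). We use these results to identify the limits.

For fixed $q$, the known results include mean values, variance bounds and sharp tail bounds. See Aistleitner, Borda and Hauke [ABH], where all four limit laws are raised as open problems. The Gaussian law for the length is described in [LS] as a longstanding conjecture.

### 1.3. The method

The first half of the continued fraction of $a/q$ varies slowly with $a$. The second half varies slowly with $\bar a$. The same is true of the two halves of the geodesic from $\infty$ to $a/q$. The following estimate makes the halves asymptotically independent.

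**Theorem 3.** *Fix $\varepsilon>0$ and $N\ge1$. There is $\delta>0$ with the following property. If $\alpha,\beta:\mathbb Z/q\to\mathbb C$ are bounded by $1$ and*
$$\sum_{b\bmod q}\big(|\alpha(b+1)-\alpha(b)|+|\beta(b+N)-\beta(b)|\big)\le q^{1-\varepsilon},$$
*then $\mathbb E_q\,\alpha(a)\beta(\bar a)=\mathbb E_q\alpha\cdot\mathbb E_q\beta+O_{\varepsilon,N}(q^{-\delta})$.*

Estimates of this type, and the idea of applying them to the two ends of a continued fraction, come from work on Zaremba's conjecture by Moshchevitin, Murphy and Shkredov [MMS] and Shkredov [Sh]. Zhang [Zh] recently obtained such an estimate for all moduli, using sum-product theorems and a gluing argument.

We give a new, short proof for all $q$ in §§2–3. It follows the Bourgain–Gamburd scheme [BG], but uses neither a sum-product theorem nor Helfgott's theorem. Sections 4–5 prove Theorem 1, and §6 proves Theorem 2.

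We do not obtain rates in the limit laws. We also do not treat the separate conjecture of Mazur and Rubin on modular symbols modulo $p$.

Throughout,
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad v(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$

## 2. Approximate groups containing many small unipotents

A *$K$-approximate group* is a finite set $A=A^{-1}$ containing $1$ such that $A^2$ is covered by at most $K$ left translates of $A$. Then $A^m$ is covered by $K^{m-1}$ translates of $A$. Consequently, for any subgroup $U$, the set $A^m\cap U$ is covered by $K^{m-1}$ translates of $A^2\cap U$.

The next lemma lets us avoid zero divisors.

**Lemma 4.** *Let $m=\gcd(b,c,q)$. Among $X$ consecutive integers $h$, at most $\tau(q)$ satisfy $\gcd(b+ch,q)>mX$.*

*Proof.* Suppose $h\ne h'$ give the same gcd $d$. Then $d$ divides $c(h-h')$, $b(h-h')$ and $q$. Hence $d\mid m(h-h')$ and $d\le mX$. So each larger divisor of $q$ occurs at most once. ∎

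**Proposition 5.** *Let $q\ge2$, let $H$ be an integer with $q^\varepsilon\le H\le q$, and let $K\ge\tau(q)$. Let $A\subset SL_2(\mathbb Z/q)$ be a $K$-approximate group. Suppose that for every integer $1\le X\le H$,*
$$\#\{0\le h<X:u(h)\in A\}\ge X/K,\qquad \#\{0\le h<X:v(h)\in A\}\ge X/K.\tag{1}$$
*Then $|A|\ge K^{-C}(q/H)^3$, where $C$ depends only on $\varepsilon$.*

*Proof.* Write $x\lesssim y$ for $x\le K^{O_\varepsilon(1)}y$. We may assume that $H$ exceeds any fixed power of $K$, since otherwise $q\lesssim1$ and the claim is trivial. We use repeatedly that multiplication by $z$ on $\mathbb Z/q$ is $\gcd(z,q)$-to-one.

Put $X_0=\lceil4K^2\rceil$. Let $\mathcal U,\mathcal V$ be the two sets in (1) for $X=X_0$. Each has at least $4\tau(q)$ elements.

**Step 1: $A$ has few first columns.** Let $\mathcal O=Ae_1$. We show that
$$|\mathcal O|^3\lesssim|A|^2.\tag{2}$$
This is an inequality of Larsen–Pink type; compare [He].

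Write $[\xi,\eta]$ for the determinant of two vectors in $(\mathbb Z/q)^2$. Call a triple in $(A^3e_1)^3$ *good* if each of its three pairwise determinants has gcd at most $X_0^3$ with $q$.

Let $\eta=(x,y)$ be primitive modulo $q$. By Lemma 4, there is $h'\in\mathcal V$ such that $y'=y+h'x$ has $\gcd(y',q)\le X_0$. For any primitive $\xi=(x_0,y_0)$,
$$[\xi,u(h)v(h')\eta]=(x_0y'-y_0x)-hy_0y'.$$
The number $\gcd(x_0y'-y_0x,\,y_0y',\,q)$ divides both $x_0y'^2$ and $y_0y'^2$. It therefore divides $\gcd(y'^2,q)\le X_0^2$. By Lemma 4, the determinant has gcd at most $X_0^3$ with $q$ for all but $\tau(q)$ values $h\in\mathcal U$. We can thus choose one $h$ that works for two given vectors $\xi$.

It follows that every triple in $\mathcal O^3$ becomes good after its second and third vectors are multiplied by suitable elements of $u(\mathcal U)v(\mathcal V)$. So there are at least $X_0^{-4}|\mathcal O|^3$ good triples.

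Fix a nonzero $h_0\in\mathcal U$. For $\xi=(x,y)=ge_1$ with $g\in A^3$, put
$$T_\xi=gu(h_0)g^{-1}=I+h_0N_\xi\in A^7,\qquad N_\xi=\begin{pmatrix}-xy&x^2\\-y^2&xy\end{pmatrix}.$$
Given $T_\xi$, there are at most $h_0^3$ possibilities for $N_\xi$. Given $N_\xi$, the primitive vector $\xi$ is determined up to a square root of $1$ modulo $q$, of which there are at most $2\tau(q)$. So the fibres of $\xi\mapsto T_\xi$ have size $\lesssim1$.

Write $T_i=T_{\xi_i}$, and map each good triple to
$$(T_1T_2^{-1},\,T_1T_3^{-1})\in A^{14}\times A^{14}.$$
To prove (2), it suffices to show that this map has fibres of size $\lesssim1$.

Fix a good triple. Any other triple in its fibre has $T_i'=T_i(I+Z)$ for a single matrix $Z$. Put $s=\operatorname{tr}Z$. Since $\operatorname{tr}T_i'=2$ and $\det(I+Z)=1$,
$$h_0\operatorname{tr}(N_{\xi_i}Z)=-s\quad(i=1,2,3),\qquad s+\det Z=0.$$
We have $\operatorname{tr}(N_\xi Z)=x^2Z_{21}+xy(Z_{22}-Z_{11})-y^2Z_{12}$. By Vandermonde's formula, the linear map $Z\mapsto\big(\operatorname{tr}Z,(h_0\operatorname{tr}(N_{\xi_i}Z))_{i\le3}\big)$ has determinant
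$$D=\pm2h_0^3[\xi_1,\xi_2][\xi_1,\xi_3][\xi_2,\xi_3],$$
and $\gcd(D,q)\lesssim1$. Cramer's rule gives $DZ=sW$, where $W$ depends only on the fixed triple. Each $s$ therefore allows $\lesssim1$ matrices $Z$, and
$$s\,(D^2+s\det W)\equiv0\pmod q.$$

Consider the solutions with $\gcd(s,q)=d$. They satisfy $d\mid s$ and $(q/d)\mid D^2+s\det W$. If one exists, then $d_1=\gcd(\det W,q/d)$ and $d_2=\gcd(d,q/d)$ both divide $\gcd(D^2,q)$. The two conditions determine $s$ modulo $\operatorname{lcm}(d,q/(dd_1))$, which is at least $q/(d_1d_2)$. In total there are at most $\tau(q)\gcd(D^2,q)^2\lesssim1$ values of $s$. This proves (2).

**Step 2: the unipotent part.** Put $S=\{x\in\mathbb Z/q:u(x)\in A^2\}$. Then $S=-S$, and $S+S$ is covered by $K^3$ translates of $S$. Two elements of $A$ with the same first column differ by an element of $u(S)$. By (2),
$$|S|\ge|A|/|\mathcal O|\gtrsim|A|^{1/3}.\tag{3}$$

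By Lemma 4 and the pigeonhole principle, there are $h_1\in\mathcal U$ and $S'\subset S+h_1$ such that $|S'|\ge|S|/X_0$ and $\gcd(x,q)\le X_0$ for all $x\in S'$. Put $Y=\lfloor\sqrt H\rfloor$ and
$$\mathcal Y=\{1\le y<Y:\ v(y)\in A,\ \gcd(y,q)\le X_0\}.$$
By (1) and Lemma 4,
$$|\mathcal Y|\ge Y/K-1-\tau(q)(Y/X_0+1)\ge Y/(2K).$$

Let $E_y=y^2S'$ and $E=\bigcup_{y\in\mathcal Y}E_y$. Then $|E_y|\gtrsim|S|$. For each $z\in E$, choose a representation $z=y^2x$. The matrix $g_z=v(y)u(x)v(-y)\in A^5$ has lower left entry $-z$, and $\gcd(z,q)\le X_0^3$.

Passing from $g_z$ to $u(x_1)g_zu(x_2)$ preserves the lower left entry and changes the diagonal entries by $-zx_1$ and $-zx_2$. Letting $x_1,x_2$ range over $S$ gives $|E||S|^2\lesssim|A^9|\lesssim|A|$. With (3), this yields
$$|S|^3\lesssim|A|,\qquad |E|\lesssim|S|.\tag{4}$$

**Step 3: $S$ is almost invariant under a dilation.** By Cauchy–Schwarz and (4),
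$$\sum_{y,y'\in\mathcal Y}|E_y\cap E_{y'}|\ge\frac1{|E|}\Big(\sum_y|E_y|\Big)^2\gtrsim Y^2|S|.$$
Each term is at most $|S|$, so $\gtrsim Y^2$ pairs have $|E_y\cap E_{y'}|\gtrsim|S|$. For $B\ge1$, only $O(Y^2/B)$ pairs have $\gcd(y,y')\ge B$ or $\max(y,y')\le Y/B$. Taking $B$ to be a large fixed power of $K$, we find $y\ge y'$ in $\mathcal Y$ such that
$$y\gtrsim Y,\qquad\gcd(y,y')\lesssim1,\qquad |P|\gtrsim|S|,\quad\text{where }P=E_y\cap E_{y'}.$$

Put $t=y^2$ and $t'=y'^2$. Since $P\subset tS'$, we have $|tS+P|\le|S+S|\lesssim|P|$. By Ruzsa's covering lemma, $tS$ is covered by $\lesssim1$ translates of $P-P\subset t'(S+S)$. Hence $tS$ is covered by $\lesssim1$ translates of $t'S$.

**Step 4: digit expansions.** Let $W_j$ be the sumset $\sum_{i=0}^jt^it'^{\,j-i}S$. Since $W_j=tW_{j-1}+t'^{\,j}S$, induction shows that $W_j$ is covered by $K^{O_\varepsilon(j)}$ translates of $t'^{\,j}S$. Let $k$ be maximal with $H^k\le q$. Then $1\le k\le1/\varepsilon$, so $|W_{k-1}|\lesssim|S|$.

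Put $t_0=t/\gcd(t,t')$, so that $H\lesssim t_0\le H$. The set $W_{k-1}$ contains the residues of the integers
$$\sum_{i=0}^{k-1}b_it^it'^{\,k-1-i},\qquad0\le b_i<t_0,\quad u(b_i)\in A.$$
These integers are distinct: after dividing by $\gcd(t,t')^{k-1}$, one recovers $b_0,b_1,\dots$ successively by reduction modulo $t_0$. They lie in $[0,kq)$, and by (1) there are at least $(t_0/K)^k$ of them.

Thus $|S|\gtrsim H^k>q/H$. The proposition now follows from (4). ∎

## 3. Proof of Theorem 3

We use the weighted Balog–Szemerédi–Gowers lemma of Bourgain and Gamburd, in the form given in [Ta, §1.4].

> Let $\nu$ be a symmetric probability measure on a finite group, and let $K\ge2$. If $\|\nu*\nu\|_2>K^{-1}\|\nu\|_2$, then for some $K_1\ll K^{O(1)}$ there are a $K_1$-approximate group $B$ and an element $x$ with $|B|\le K_1\|\nu\|_2^{-2}$ and $\nu(xB)\ge1/K_1$.

Let $\mu^+$ and $\mu^-$ be the laws of $u(h)$ and $v(Nh)$, where $h$ is a uniform integer in $[-H,H]$. The *level* of an irreducible representation of $SL_2(\mathbb Z/q)$ is the least $r\mid q$ such that it factors through $SL_2(\mathbb Z/r)$.

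**Proposition 6.** *For each $\varepsilon>0$ there is $\delta>0$ such that, if $\pi$ is an irreducible unitary representation of level $q$ and $H\ge q^\varepsilon$ is an integer, then*
$$\|\pi(\mu^-)\pi(\mu^+)\|\ll_{\varepsilon,N}q^{-\delta}.$$

*Proof.* We may assume that $\varepsilon\le1/20$ and that $q$ is large.

First recall the dimension bound. The representation $\pi$ is a tensor product of representations $\pi_p$ of level $p^k\,\|\,q$. The conjugates of $u(p^{k-1})$ generate the kernel of reduction from $p^k$ to $p^{k-1}$. So $\pi_p(u(1))$ has a primitive $p^k$-th root of unity $\zeta$ as an eigenvalue. Conjugation by diagonal matrices gives the eigenvalues $\zeta^{t^2}$ for all units $t$, and there are at least $p^k/8$ of these. Hence $\dim\pi\ge q/\tau(q)^3$.

Let $\nu_j$ be the $2^j$-fold convolution power of $\mu^+*\mu^-*\mu^-*\mu^+$. Put $K=q^\kappa$, with $\kappa>0$ small in terms of $\varepsilon$. Since $q^{-3/2}\le\|\nu_j\|_2\le1$, some $j\le2/\kappa$ satisfies $\|\nu_j*\nu_j\|_2>K^{-1}\|\nu_j\|_2$. Take $B$ and $K_1$ from the lemma.

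The last two factors of $\nu_j$ are $\mu^-$ and $\mu^+$. Conditioning on all factors but one, we find elements $g,g'$ and an integer $h_0$ with
$$\mu^+(gB)\ge1/K_1,\qquad\mu^-\big(g'Bu(-h_0)\big)\ge1/K_1.$$
Let $A=u(h_0)B^2u(-h_0)$, a $K_1^3$-approximate group. If $u(h),u(h')\in gB$, then $u(h'-h)\in A$. If $v(Nh),v(Nh')\in g'Bu(-h_0)$, then $v(N(h'-h))\in A$.

Given $X\le H$, divide $[-H,H]$ into intervals of length $X$ in the first case and $\lceil X/N\rceil$ in the second. Taking differences within the most populated interval proves (1) with $2NK_1$ in place of $K$.

Now apply Proposition 5 with parameters $\lceil q^\varepsilon\rceil$ and $\max(2NK_1^3,\tau(q))$. For small $\kappa$ it gives
$$\|\nu_j\|_2^2\le K_1^2/|A|\le q^{-3+3\varepsilon+O_\varepsilon(\kappa)}\le q^{-5/2}.$$
Put $T=\pi(\mu^-)\pi(\mu^+)$, so that $\pi(\nu_j)=(T^*T)^{2^j}$. By Plancherel's formula,
$$\dim\pi\cdot\|T\|^{2^{j+2}}\le q^3\|\nu_j\|_2^2\le q^{1/2}.$$
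Since $j$ is bounded in terms of $\varepsilon$, the proposition follows. ∎

*Proof of Theorem 3.* Subtract a constant from $\alpha$ so that $\sum_{b\bmod q}\alpha(b)=0$. It suffices to prove $\mathbb E_q\alpha(a)\beta(\bar a)\ll q^{-\delta}$, because the case $\beta=1$ then bounds $\mathbb E_q\alpha$.

Regard $\alpha$ as a function on $\mathbb P^1(\mathbb Z/q)$ supported on the points $(b:1)$, and $\beta$ as one supported on the points $(1:b)$. Then
$$\varphi(q)\,\mathbb E_q\alpha(a)\beta(\bar a)=\langle\alpha,\overline\beta\rangle.$$
The matrices $u(h)$ act by translation on the first set of points, and the matrices $v(h)$ act by translation on the second. With $H=\lceil q^{\varepsilon/2}\rceil$, the hypothesis gives
$$\langle\alpha,\overline\beta\rangle=\langle\mu^-\mu^+\alpha,\overline\beta\rangle+O(q^{1-\varepsilon/2}).$$

Decompose $\ell^2(\mathbb P^1(\mathbb Z/q))=\bigoplus_{r\mid q}V_r$ according to the level of the irreducible constituents. We have $\|\alpha\|_2,\|\beta\|_2\ll\sqrt q$. By Proposition 6, the levels $r>q^{\varepsilon/4}$ contribute $O(q^{1-\delta'})$ for some $\delta'>0$.

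Let $r\le q^{\varepsilon/4}$, and let $\eta\in V_r$ be a unit vector. The function $b\mapsto\eta(b:1)$ has period $r$, so $\sum_{b\bmod r}|\eta(b:1)|\le r/\sqrt q$. Hence $(\mu^+\eta)(b:1)$ is a constant plus $O(r/(H\sqrt q))$. Since $\alpha$ has sum zero, $\langle\mu^+\alpha,\eta\rangle\ll r\sqrt q/H$. The small levels therefore contribute $O(\tau(q)q^{1-\varepsilon/4})$.

Dividing by $\varphi(q)=q^{1-o(1)}$ completes the proof. ∎

## 4. Averages along horocycles

In §§4–5, $c>0$ is a small constant and $C$ is a large one. Both may change from line to line.

Let $G=PSL_2(\mathbb R)$ and $g_t=\operatorname{diag}(e^{-t/2},e^{t/2})$. Let $m$ be the Haar probability measure on $\Gamma(N)\backslash G$. We consider smooth functions $\Phi$ on this space with all derivatives bounded. Let $\mathcal S(\Phi)$ be the sum of the sup norms of the left-invariant derivatives of $\Phi$ up to a fixed large order. Then
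$$\mathcal S(\Phi\Phi')\ll\mathcal S(\Phi)\mathcal S(\Phi'),\qquad\mathcal S(\Phi(\cdot\,g))\ll\|g\|^C\mathcal S(\Phi).$$

Put $\Phi_t(x)=\Phi(u(x)g_t)$, and write $\langle\cdot\rangle$ for the mean over $x\in\mathbb R/N\mathbb Z$. Since $u(x)g_tu(y)=u(x+e^{-t}y)g_t$, we have $\partial_x^j\Phi_t\ll e^{jt}\mathcal S(\Phi)$ for $j\le2$.

We use the standard effective equidistribution of closed horocycles and decay of matrix coefficients (see [Sa] and [Ve, §9]):
$$\langle\Phi_t\rangle=m(\Phi)+O(\mathcal S(\Phi)e^{-ct}),\tag{5}$$
$$m\big(\Phi(\cdot\,g)\Phi'\big)=m(\Phi)m(\Phi')+O(\mathcal S(\Phi)\mathcal S(\Phi')\|g\|^{-c}).\tag{6}$$

The next lemma uses an averaging argument of Venkatesh [Ve].

**Lemma 7.** *Let $\Lambda\ge1$, and let $F$ be a function on $\mathbb R/N\mathbb Z$ with $|F|\le1$ and $|F'|\le\Lambda$. If $m(\Phi)=0$, then uniformly in $n\in\mathbb Z$ and $t\in\mathbb R$,*
$$\langle F(x)e(nx/N)\Phi_t(x)\rangle\ll\mathcal S(\Phi)(\Lambda e^{-t})^c.$$

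*Proof.* We may assume that $\mathcal S(\Phi)=1$ and $z=\Lambda e^{-t}\le1$. For $Y\ge1$ put
$$\Psi(g)=\frac1Y\int_0^Ye(ne^{-t}y/N)\,\Phi(gu(y))\,dy.$$
A change of variable in $x$ shows that replacing $\Phi$ by $\Psi$ changes the mean by $O(zY)$. By (5) and (6),
$$\langle|\Psi_t|^2\rangle=m(|\Psi|^2)+O(Y^Ce^{-ct})\ll Y^{-c}+Y^Cz^c.$$
Apply Cauchy–Schwarz, and take $Y$ to be a small power of $1/z$. ∎

**Lemma 8.** *Let $\gcd(d_0,q,N)=1$, and let*
$$\mathcal D=\{d\bmod qN:\ d\equiv d_0\ (\mathrm{mod}\ N),\ \gcd(d,q)=1\}.$$
*Suppose that $1\le\Lambda\le q$, that $|F^{(j)}|\le\Lambda^j$ for $j=0,1,2$, and that $t\le\log q$. Then*
$$\frac1{|\mathcal D|}\sum_{d\in\mathcal D}F(d/q)\Phi_t(d/q)=\langle F\Phi_t\rangle+O\big(\mathcal S(\Phi)q^{o(1)}(\Lambda/q)^c\big).$$

*Proof.* Assume $\mathcal S(\Phi)=1$. For $n\ne0$, the $n$-th Fourier coefficient of $F\Phi_t$ is $O(B(|n|))$, where
$$B(y)=\min\big((\Lambda/y)^c,(q/y)^2\big),\qquad c\le\tfrac12.$$
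The second bound follows from two integrations by parts. For the first, we may assume $|n|\ge\Lambda$. If $e^t\le\sqrt{\Lambda|n|}$, integrate by parts once. Otherwise apply Lemma 7 to $\Phi-m(\Phi)$, and integrate the remaining term $m(\Phi)F$ by parts.

We have $|\mathcal D|=q\prod_{p\mid q,\,p\nmid N}(1-1/p)\ge\varphi(q)$. By Möbius inversion, $\sum_{d\in\mathcal D}e(nd/(qN))$ is a signed sum of at most $\tau(q)$ sums over cosets of subgroups of $\mathbb Z/qN$. A coset of size $r$ contributes at most $r$, and contributes zero unless $r\mid n$.

Since $B$ is decreasing,
$$r\sum_{j\ge1}B(rj)\le\int_0^\infty B(y)\,dy\ll q(\Lambda/q)^{c/2}.$$
For the last bound, split the integral at $q(q/\Lambda)^{c/2}$. The lemma follows. ∎

Now let $\psi$ be a real-valued cuspidal automorphic form on $\Gamma(N)\backslash G$. All its derivatives are bounded, $m(\psi)=0$, $\langle\psi_t\rangle=0$, and $\psi_t\ll e^{-|t|}$ for $t\le0$. Put
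$$\rho(s)=m\big(\psi\cdot\psi(\cdot\,g_s)\big),\qquad\sigma^2=\int_{\mathbb R}\rho(s)\,ds,\qquad I(S,T)=\int_S^T\psi_t\,dt.$$
The function $\rho$ is even, and it decays exponentially by (6). With $b_0=\int|s|\rho(s)\,ds$, this gives
$$\int_0^T\!\!\int_0^T\rho(s-t)\,ds\,dt=\sigma^2T-b_0+O(e^{-cT}).\tag{7}$$

**Lemma 9.** *(a) For all real $s,t$,*
$$\langle\psi_t\psi_s\rangle=\mathbf 1_{s,t\ge0}\,\rho(s-t)+O(e^{-c\max(|s|,|t|)}).$$
*Hence there is a constant $b(\psi)$ such that $\langle I(-\infty,T)^2\rangle=\sigma^2T+b(\psi)+O(e^{-cT})$ for $T\ge0$.*

*(b) Let $m_k$ be the $k$-th moment of the standard normal law. For fixed $k$, uniformly in $0\le S\le T\le L$ as $L\to\infty$,*
$$\langle I(S,T)^k\rangle=m_k\sigma^k(T-S)^{k/2}+o(L^{k/2}).$$

*Proof.* (a) Let $t\le s$. If $t\ge0$, then Lemma 7 with $F$ a multiple of $\psi_t$, and (5), give respectively
$$\langle\psi_t\psi_s\rangle\ll e^{-c(s-t)},\qquad\langle\psi_t\psi_s\rangle=\rho(s-t)+O(e^{C(s-t)-ct}).$$
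Use the first when $s-t\ge\kappa s$ and the second otherwise, for a small fixed $\kappa$.

If $t<0$, the mean is $O(e^{-|t|})$. It is also $O(e^{-c|s|})$, by Lemma 7 if $s\ge0$ and by decay if $s<0$. This proves the first assertion. The second follows by integration and (7).

(b) We use induction on $k$, the case $k=0$ being trivial. Put $I=I(S,T)$, $M_k(T)=\langle I^k\rangle$ and $\Delta=(\log L)^2$. For $T\le S+\Delta^2$ the claim is trivial. Otherwise put $I_1=I(S,T-\Delta)$ and $I_2=I(S,T-\Delta^2)$. Since $\psi$ is bounded,
$$I^{k-1}=I_1^{k-1}+(k-1)I_2^{k-2}(I-I_1)+O(\mathcal E),$$
where $\mathcal E=0$ for $k\le2$ and $\mathcal E=\Delta^3(|I|+\Delta^2)^{k-3}$ for $k\ge3$. Terms with the factor $k-1$ are absent when $k=1$. By induction and Hölder's inequality, $\langle\mathcal E\rangle=o(L^{k/2-1})$.

Lemma 7 gives $\langle I_1^{k-1}\psi_T\rangle\ll L^ke^{-c\Delta}$. Next, $(I-I_1)\psi_T=\Phi_T$, where
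$$\Phi=\psi\int_{-\Delta}^0\psi(\cdot\,g_s)\,ds,\qquad\mathcal S(\Phi)\ll e^{C\Delta},\qquad m(\Phi)=\tfrac12\sigma^2+O(e^{-c\Delta}).$$
Applying Lemma 7 to $\Phi-m(\Phi)$ gives
$$\langle I_2^{k-2}\Phi_T\rangle=m(\Phi)\langle I_2^{k-2}\rangle+O(L^ke^{C\Delta-c\Delta^2}).$$
Also $I_2^{k-2}=I^{k-2}+O(\mathcal E)$. Therefore
$$M_k'(T)=k\langle I^{k-1}\psi_T\rangle=\tfrac12k(k-1)\sigma^2M_{k-2}(T)+o(L^{k/2-1}).$$
Integrate, using $m_1=0$ and $m_k=(k-1)m_{k-2}$. ∎

## 5. Proof of Theorem 1

**Proposition 10.** *Let $\psi$ be a real-valued cuspidal automorphic form on $\Gamma_0(N)\backslash G$, and put $P=\int_{\mathbb R}\psi_t(a/q)\,dt$. For every fixed $k$,*
$$\mathbb E_qP^k=m_k(2\sigma^2\log q)^{k/2}+o\big((\log q)^{k/2}\big).$$
*Moreover, $\mathbb E_qP\ll q^{-\delta}$ and $\mathbb E_qP^2=2\sigma^2\log q+D+O(q^{-\delta})$ for some $\delta>0$, where $D$ depends only on $\psi$ and $\gcd(q,N)$.*

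*Proof.* Put $\ell=\log q$. The value of $\delta>0$ may decrease during the proof.

**Step 1: reflection.** Let $ad\equiv-1\pmod q$. Take $\gamma=\left(\begin{smallmatrix}a&*\\q&-d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Direct multiplication gives
$$u(a/q)g_t=\gamma\,u(d/q)g_{2\ell-t}\,w.$$
Thus
$$\psi_t(a/q)=\psi^{(d)}_{2\ell-t}(d/q),\qquad\text{where }\psi^{(d)}(g)=\psi(\gamma gw).\tag{8}$$
In particular, the integral defining $P$ converges.

The function $\psi^{(d)}$ is a real cusp form on $\Gamma(N)\backslash G$ with the same correlation function $\rho$ as $\psi$. It depends only on the point $(q:-d)\in\mathbb P^1(\mathbb Z/N)$. This defines $\psi^{(d)}$ whenever $\gcd(d,q,N)=1$, and only finitely many forms occur. The quantity $\psi^{(d)}_s(d/q)$ has period $q$ in $d$, because $d\mapsto d+q$ replaces the coset of $\gamma$ by that of $\gamma u(-1)$.

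To compute $\mathbb E_q$, we may take $d$ uniform among the residues modulo $qN$ that are coprime to $q$. Its class $d_0$ modulo $N$ is then uniform subject to $\gcd(d_0,q,N)=1$. Lemma 8 applies after conditioning on $d_0$. In the same way, it applies to averages over $a$.

**Step 2: independence of the two ends.** Fix a small $\eta>0$. Write $P=X+Z+Y$, where $X,Z,Y$ are the integrals over
$$t<(1-\eta)\ell,\qquad|t-\ell|\le\eta\ell,\qquad t>(1+\eta)\ell.$$
Then $X$ is the value at $a/q$ of the function $I(-\infty,(1-\eta)\ell)$. This function is $O(\ell)$, and its $j$-th derivative is $O(q^{j(1-\eta)})$ for $j=1,2$. By (8), $Y$ is the value at $d/q$ of the corresponding function for $\psi^{(d)}$.

These formulas define $X$ and $Y$ on all residues $a$ and $d$ modulo $q$, if we put $Y=0$ when $\gcd(d,q,N)>1$. They change by $O(q^{-\eta})$ under $a\mapsto a+1$ and $d\mapsto d+N$. Since $d\equiv-\bar a$, Theorem 3 applies to their normalized powers. For fixed $i,j,\eta$ it gives
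$$\mathbb E_qX^iY^j=\mathbb E_qX^i\cdot\mathbb E_qY^j+O(q^{-\delta}).\tag{9}$$

**Step 3: all moments.** Use Lemma 8 with $\Phi=1$, then Lemma 9(b) and $I(-\infty,0)=O(1)$. The moments of both $X/\sqrt\ell$ and $Y/\sqrt\ell$ tend to those of a centred normal law of variance $(1-\eta)\sigma^2$. By (9), the moments of $(X+Y)/\sqrt\ell$ tend to those of a centred normal law of variance $2(1-\eta)\sigma^2$.

For the middle piece, $Z=\Phi_\ell(a/q)$ with $\Phi=\int_{-\eta\ell}^{\eta\ell}\psi(\cdot\,g_s)\,ds$, and $\mathcal S(\Phi^{2k})\ll q^{Ck\eta}$. If $\eta$ is small in terms of $k$, then Lemma 8 with $F=1$, and Lemma 9(b), give
$$\mathbb E_qZ^{2k}=m_{2k}(2\eta\sigma^2\ell)^k+o(\ell^k).$$
Expand $P^k$ and apply Hölder's inequality to the terms containing $Z$. Letting $q\to\infty$ and then $\eta\to0$ proves the moment formula.

**Step 4: mean and variance.** The ranges $t<-\ell$ and $t>3\ell$ contribute $O(1/q)$ to $P$. Since $\langle\psi_t\rangle=\langle\psi^{(d)}_t\rangle=0$, Lemma 8 and (8) show that $\mathbb E_qP$ and $\mathbb E_qX$ are $O(q^{-\delta})$. By (9), $\mathbb E_qXY\ll q^{-\delta}$.

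We claim that for a sufficiently small fixed $\eta$,
$$\mathbb E_q\,\psi_t(a/q)\psi_s(a/q)=\langle\psi_t\psi_s\rangle+O(q^{-\delta})\qquad\text{for }t\le s\le(1+\eta)\ell.\tag{10}$$
Let $\kappa\ge\eta$ be another small constant. There are two cases.

- If $t\ge(1-\kappa)\ell$, apply Lemma 8 at time $\ell$, with $F=1$ and $\Phi=\psi(\cdot\,g_{t-\ell})\psi(\cdot\,g_{s-\ell})$. The error is $O(q^{C\kappa-c})$.
- If $t<(1-\kappa)\ell$, apply it at time $s'=\min(s,\ell)$, with $F$ a multiple of $\psi_t$, $\Lambda=q^{1-\kappa}$ and $\Phi=\psi(\cdot\,g_{s-s'})$. The error is $O(q^{C\eta-c\kappa})$.

Choosing first $\kappa$ and then $\eta$ proves (10). The same proof applies to $\psi^{(d)}$, conditionally on $d_0$.

Integrate (10), and use Lemma 9(a) and (7). We obtain
$$\begin{aligned}
\mathbb E_q(X+Z)^2&=(1+\eta)\sigma^2\ell+b(\psi)+O(q^{-\delta}),\\
\mathbb E_q(Z+Y)^2&=(1+\eta)\sigma^2\ell+b^*+O(q^{-\delta}),\\
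\mathbb E_qZ^2&=2\eta\sigma^2\ell-b_0+O(q^{-\delta}),
\end{aligned}$$
where $b^*$ is the mean of $b(\psi^{(d_0)})$ over the admissible classes $d_0$.

Modulo $N$, the number $q$ is a unit times $\gcd(q,N)$. So the multiset of points $(q:-d_0)$, and hence $b^*$, depends only on $\gcd(q,N)$. The identity
$$P^2=(X+Z)^2+(Z+Y)^2-Z^2+2XY$$
now gives the result, with $D=b(\psi)+b^*+b_0$. ∎

*Proof of Theorem 1.* There is a cuspidal automorphic form $\Psi$ on $\Gamma_0(N)\backslash G$ such that
$$\Psi_t(x)=\sum_{n\ne0}\frac{\lambda(n)}{\sqrt{|n|}}W_{\operatorname{sgn}n}(|n|e^{-t})e(nx),\qquad\int_0^\infty W_+\frac{dy}y=1,\qquad\int_0^\infty W_-\frac{dy}y=0.$$
Here $W_\pm(y)$ is $O(y^c)$ at $0$ and decays exponentially at infinity.

In the holomorphic case, take the usual lift of $(2\pi)^{k/2}\Gamma(k/2)^{-1}f$, with $W_-=0$. In the Maass case, take a linear combination of $g\mapsto f(gi)$ and its derivative along $u$. At $u(x)g_t$ these equal $f$ and $y\,\partial_xf$, with $y=e^{-t}$. Their kernels are respectively even and odd in $n$. The integrals of the kernels against $dy/y$ are nonzero multiples of products of gamma values, so the required combination exists.

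Taking Mellin transforms and continuing analytically, separately for the two terms in the Maass case, gives
$$L(\tfrac12,f,x)=\int_{\mathbb R}\Psi_t(x)\,dt\qquad(x\in\mathbb Q).$$

Apply Proposition 10 to $\psi=\operatorname{Re}(e^{-i\theta}\Psi)$. By Parseval's identity and the Rankin–Selberg estimate,
$$\langle I(-\infty,T)^2\rangle=\frac12\sum_{1\le n\le e^T}\frac{|\lambda(n)|^2}n+O(1)\sim\frac{R_f}2\,T.$$
So $2\sigma^2=R_f$ for every $\theta$, which proves (b). Part (a) follows from the method of moments and the Cramér–Wold theorem. The mixed moments converge by polarization. ∎

## 6. Proof of Theorem 2

Put $\ell=\log q$. We show that each statistic has asymptotically the same law for all denominators $q'\in[q/\ell,q]$. These denominators account for all but $o(1)$ of the reduced fractions of denominator at most $q$. The averaged theorems quoted in §1.2 then give the result.

Since $\log q'=\ell+O(\log\ell)$, we may use $\ell$ in every normalization. All estimates below are uniform in $q'$. For (b) we use the Barkan–Hickerson formula [Hi],
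$$12s(a,q')=\sum_j(-1)^{j+1}a_j+O(1).$$

Let $q_j(x)$ be the denominators of the convergents of $x\in(0,1)$. Let $w_Q(x)$ be the word of digits $a_j(x)$ with $q_j(x)\le Q$. There are $O(Q^2)$ possible words, and each occurs on an interval, up to endpoints. So $w_Q$ is a step function with $O(Q^2)$ jumps. The same holds on $\mathbb R/\mathbb Z$ for
$$w_Q^*(x)=\big(w_Q(\|x\|),\ \mathbf 1_{(0,1/2)}(x)\big),$$
where $\|x\|$ is the distance to the nearest integer.

If $a/q'=[0;a_1,\dots,a_n]$ with $a_n\ge2$ and $q'>2$, then
$$[0;a_n,\dots,a_1]=q_{n-1}/q'<\tfrac12,\qquad\bar a\equiv(-1)^{n-1}q_{n-1}\pmod{q'}.$$
So for $Q<q'/2$, the value $w^*_Q(\bar a/q')$ records the parity of $n$ and the longest final segment of the word whose continuant is at most $Q$.

Fix a small $\eta>0$, and put
$$\omega=\ell^{1/8},\qquad Q=q^{1/2-\eta},\qquad Q_1=\sqrt{q'}/\omega.$$

**Step 1: each end is distributed as for a random real number.** Let $H=\lceil\omega\rceil$ and $n_H(b)=\#\{1\le h\le H:\gcd(b+h,q')=1\}$. The bound of Hausman and Shapiro [HS] is
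$$\sum_{b\bmod q'}\big(n_H(b)-H\varphi(q')/q'\big)^2\ll H\varphi(q').$$
Let $F$ be any function of $w_{Q_1}(x)$, or of $w^*_{Q_1}(x)$, with $|F|\le1$. Shifting by $h\le H$ and applying Cauchy–Schwarz gives
$$\begin{aligned}
\mathbb E_{q'}F(a/q')&=\frac1{H\varphi(q')}\sum_bn_H(b)F(b/q')+O\Big(\frac{HQ_1^2}{\varphi(q')}\Big)\\
&=\int_0^1F+O\Big(\sqrt{\frac{q'}{H\varphi(q')}}+\frac{HQ_1^2}{\varphi(q')}\Big)=\int_0^1F+o(1).
\end{aligned}\tag{11}$$
The last step uses $q'/\varphi(q')\ll\log\ell$.

**Step 2: the central digits are small.** Continuants satisfy
$$\mathcal K(w)\mathcal K(w')\le\mathcal K(ww')\le2\mathcal K(w)\mathcal K(w').$$
Since $q'>2Q_1^2$, the segments $w_{Q_1}(a/q')$ and $w^*_{Q_1}(\bar a/q')$ leave a nonempty central word between them. After its first and last digits are removed, this word has continuant at most $q'/Q_1^2=\omega^2$. Its digit sum is then also at most $\omega^2$.

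Suppose that the first central digit exceeds $\omega$. The preceding convergent $p/r$ then has $r\le Q_1$ and
$$\Big|\frac a{q'}-\frac pr\Big|\le\frac1{r\max(Q_1,\omega r)}.$$
The number of such $a$ is
$$\ll\sum_{r\le Q_1}\Big(\frac{q'}{\max(Q_1,\omega r)}+r\Big)\ll\frac{q'\log\omega}\omega=o(\varphi(q')).$$
The same count for the reversed fraction handles the last central digit.

With probability $1-o(1)$, the central digits therefore have sum $O(\ell^{1/4})$. They do not affect any of the four limit laws.

**Step 3: the intermediate digits.** Call a random variable *negligible* if it tends to zero in probability when first $q\to\infty$ and then $\eta\to0$. Let $x$ have the Gauss distribution, and put $J=\{j:Q<q_j(x)\le Q_1\}$. We claim that there are numbers $b_1,b_2$, independent of $x$ and $q'$, for which
$$\frac{\sum_Jc(a_j)-b_1}{\sqrt\ell},\qquad\frac{\sum_Ja_j-b_2}\ell,\qquad\frac{\sum_J(-1)^ja_j}\ell,\qquad\frac{\max_Ja_j}\ell\tag{12}$$
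are all negligible.

We use the following classical facts [IK]. The digits are stationary and exponentially $\psi$-mixing, and $\mathbb P(a_1>B)\ll1/B$. The variables $z_j=-\log[0;a_j,a_{j+1},\dots]$ are square-integrable with mean $\Lambda_0=\pi^2/(12\log2)$, and
$$\log q_j=z_1+\dots+z_j+O(1).$$
Each $z_j$ is determined by $a_j,\dots,a_{j+i}$ up to an error exponentially small in $i$. So sums of $z_j$ or of $c(a_j)$ over $M$ consecutive indices have variance $O(M)$.

Let $J_0$ be the set of integers in $\big((\frac12-\eta)\ell/\Lambda_0,\ \ell/(2\Lambda_0)\big]$, so that $|J_0|\asymp\eta\ell$. Consider the two windows of radius $\ell^{2/3}$ about its endpoints. By Chebyshev's inequality, with probability $1-o(1)$ the endpoints of $J$ lie in the middle halves of these windows. With probability $1-o(1)$, every digit in the windows is at most $\ell^{3/4}$. By truncation at this level and Markov's inequality, the sum of these digits is $o(\ell)$ in probability.

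For the last three variables in (12), we may therefore replace $J$ by $J_0$. Outside an event of probability $O(\sqrt\eta)$, all digits indexed by $J_0$ are at most $B=\sqrt\eta\,\ell$. This handles the maximum. By mixing, the sum of the truncated digits $a_j\mathbf 1_{a_j\le B}$, with or without alternating signs, has variance
$$\ll|J_0|B\ll\eta^{3/2}\ell^2.$$
The alternating sum has mean $O(\log\ell)$, and we take $b_2$ to be the mean of the unsigned sum. This handles the second and third variables.

For the first variable, choose $\mu$ so that $\xi_j=c(a_j)-\mu z_j$ has mean zero. The bound on the digits in the windows shows that, with probability $1-o(1)$,
$$\sum_Jz_j=\log(Q_1/Q)+O(\log\ell)=\eta\ell+O(\log\ell).$$
The sum $\sum_{J_0}\xi_j$ has variance $O(\eta\ell)$. By the Rademacher–Menshov inequality, the largest partial sum of $\xi_j$ within a window has $L^2$ norm $O(\ell^{1/3}\log\ell)=o(\sqrt\ell)$. So we may take $b_1=\mu\eta\ell$. This proves the claim.

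If $x$ is uniform, the laws of $x$ and $\|x\|$ are bounded by a constant times Gauss measure. By (11), the claim therefore also holds for the intermediate digits at each end of $a/q'$.

**Step 4: conclusion.** Let $U$ be one of the normalized sums in (a), (b) or (c). By Steps 2 and 3,
$$U=U_1\big(w_Q(a/q')\big)+U_2\big(w_Q^*(\bar a/q')\big)+\text{a negligible error}.$$
The functions $U_1,U_2$ include the deterministic centring terms. They depend on $q$ and $\eta$, but not on $q'$. For the alternating sum, the signs in the final segment are determined by the parity recorded in $w_Q^*$.

A bounded function of $w_Q$ or $w_Q^*$ has total variation $O(Q^2)=O(q^{1-2\eta})$, so Theorem 3 applies modulo $q'$. Together with (11), it gives, for each real $\theta$,
$$\mathbb E_{q'}e^{i\theta(U_1+U_2)}=\int_0^1e^{i\theta U_1(w_Q(x))}dx\int_0^1e^{i\theta U_2(w^*_Q(x))}dx+o(1).$$
The main term does not depend on $q'$. Letting $q\to\infty$ and then $\eta\to0$, we obtain
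$$\sup_{q/\ell\le q'\le q}\big|\mathbb E_{q'}e^{i\theta U}-\mathbb E_qe^{i\theta U}\big|\longrightarrow0.$$
Average over $q'$ with weights $\varphi(q')$. The averaged limit theorems and Lévy's continuity theorem give (a), (b) and (c).

For (d), Steps 2 and 3 show that the indicator of $\max_ja_j\le t\ell$ differs negligibly from the product of the corresponding indicators for $w_Q(a/q')$ and $w_Q^*(\bar a/q')$. The same argument applies to this product. ∎
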